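\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\VV}{\mathbb V}
\newcommand{\cV}{\mathcal V}
\newcommand{\cU}{\mathcal U}
\newcommand{\g}{\mathfrak g}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm O}
\newcommand{\pr}{\mathrm{pr}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title{Open image theorems over $\overline{\mathbb Q}$ and the Tate conjecture for families of elliptic surfaces}
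\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\Q(t)$ be an elliptic curve with a finite place of multiplicative reduction, and let $P\in\Q[t]$ have large degree $m$ and Galois group $A_m$ or $S_m$. We show that the quadratic twist of $E$ by $P(t)(t-b)$ has rank $0$ over $\C(t)$ for all but finitely many $b\in\C$. Moreover, for each prime $p$ in a set of positive density, the $p$-adic Galois representation on the non-trivial part of $H^2$ of the corresponding surface has open image for all but finitely many $b\in\Qb$. No bound is placed on the degree or the height of $b$. The $p$-adic Tate conjecture follows for these surfaces.

The main ingredient is a result on arbitrary one-parameter families of surfaces over $\Q$ with geometric genus $g\ge2$ and full orthogonal monodromy. For every large prime $p$, all but finitely many of the points at which the Picard number jumps have bounded local degree at every place above $p$, and Frobenius at each such place has an eigenvalue of multiplicity greater than $g$.
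\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $B$ be a smooth, geometrically connected curve over $\Q$, and let $\pi\colon\mathcal X\to B$ be a smooth projective family of geometrically connected surfaces. Let $\VV\subset R^2\pi_*\Q(1)$ be the orthogonal complement of the N\'eron--Severi group of the geometric generic fibre. Write $(g,h,g)$ for its Hodge numbers and $n=2g+h$ for its rank. Each $b\in B(\Qb)$ gives a compatible system
\[
(\rho_{b,\ell}\colon G_{\Q(b)}\to \OO(V_{b,\ell}))_\ell .
\]
We say that the family has \emph{big monodromy} if the Zariski closure of the monodromy group of $\VV$ contains $\SO_n$. In this case, Cadoret and Tamagawa \cite{CT} proved that, for fixed $\ell$ and $d$, the image of $\rho_{b,\ell}$ is open for all but finitely many $b$ of degree at most $d$. One would like to dispense with the bound on the degree.

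\begin{question}\label{q}
Suppose that $g\ge2$ and that the family has big monodromy. Is $\rho_{b,\ell}$ irreducible for all but finitely many $b\in B(\Qb)$? In particular, does the Picard number jump at only finitely many points?
\end{question}

When $g=1$, the jumping points are dense in $B(\C)$. When $g\ge2$, they are unlikely intersections, and their finiteness is a case of the Zilber--Pink conjecture for variations of Hodge structure. For Lefschetz pencils in $\PP^3$, it is a conjecture of de Jong; see \cite{BKU}.

Our first result answers Question~\ref{q} for a large class of families of elliptic surfaces, for a positive density of primes.

\begin{theorem}\label{thm:twists}
Let $E/\Q(t)$ be an elliptic curve with multiplicative reduction at some place other than $\infty$. There is an integer $m_0$ with the following property. Let $P\in\Q[t]$ have degree $m\ge m_0$ and Galois group $A_m$ or $S_m$. Let $E^{(b)}$ be the quadratic twist of $E$ by $P(t)(t-b)$, and let $X_b$ be its elliptic surface. Then:
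\begin{enumerate}
\item The group $E^{(b)}(\C(t))$ is finite for all but finitely many $b\in\C$.
\item For each prime $p$ in a set of positive density, $\rho_{b,p}$ has open image in $\OO(V_{b,p})$ for all but finitely many $b\in\Qb$. For these $b$, the $p$-adic Tate conjecture holds in all codimensions for $X_b^{\,j}$, for every $j<n$.
\end{enumerate}
\end{theorem}

Here $n=2m+O(1)$ and $g=m/2+O(1)$. By Hilbert irreducibility, the hypothesis on $P$ holds for $100\%$ of polynomials of degree $m$.

Our second result applies to every family in Question~\ref{q}. By a \emph{Tate class} we mean a vector fixed by an open subgroup of the Galois group. By a \emph{Frobenius} at a place $w\mid p$ we mean a lift of geometric Frobenius, acting on the Weil--Deligne representation of $\rho_{b,p}$ at $w$. If the fibre has good reduction at $w$, its eigenvalues are the usual ones.

\begin{theorem}\label{thm:general}
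Suppose that $g\ge2$ and that $\mathcal X\to B$ has big monodromy. There is an integer $J$ such that, for all but finitely many primes $p$, there is an integer $e_p$ with the following property. For all but finitely many of the points $b\in B(\Qb)$ for which $V_{b,p}$ contains a non-zero Tate class, and for every place $w\mid p$ of $\Q(b)$:
\begin{enumerate}
\item $w$ has residue degree less than $J$ and ramification index at most $e_p$;
\item every Frobenius at $w$ has an eigenvalue of multiplicity at least $g+1$.
\end{enumerate}
\end{theorem}

The fibre is allowed to have supersingular or bad reduction at $w$.

\begin{corollary}\label{cor}
Let $\mathcal X\to B$ be as in Theorem~\ref{thm:general}.
\begin{enumerate}
\item Let $p$ be a prime to which the theorem applies. Suppose that no fibre over a $p$-adic field of residue degree less than $J$ has a Frobenius eigenvalue of multiplicity greater than $g$. Then the Picard number jumps at only finitely many points of $B(\C)$, and the codimension-one $p$-adic Tate conjecture holds for all but finitely many fibres over $\Qb$.
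\item Let $L/\Q$ be any $\ell$-adic Lie extension that is ramified at finitely many primes. Then the Picard number jumps at only finitely many points of $B(L)$.
\end{enumerate}
\end{corollary}

The hypothesis of (i) involves only finitely many characteristic polynomials. We cannot show that every family has a prime satisfying it, so Question~\ref{q} and de Jong's conjecture remain open in general.

Our starting point is the work of Duan--Wang--Weiss \cite{DWW}. They prove that irreducibility is independent of $\ell$, up to finitely many exceptions, for a class of five-dimensional compatible systems. Combining this with \cite{CT}, they deduce the $\ell$-adic Tate conjecture, for almost all $\ell$, for all but finitely many \emph{rational} members of four families of triple covers of an elliptic surface. Theorem~\ref{thm:twists} concerns double covers with one moving branch point, in arbitrarily large dimension, and treats all algebraic members at once. We do not address independence of $\ell$, and we have not checked the hypothesis of Corollary~\ref{cor}(i) for their families.

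Baldi--Klingler--Ullmo \cite{BKU} prove that the atypical components of Noether--Lefschetz loci of positive period dimension are not Zariski dense, while Maulik--Poonen \cite{MP} prove that the jumping locus is nowhere $p$-adically dense. Neither result limits the number of isolated points. For curves in Shimura varieties much more is known, including Papas's recent theorem for $Y(1)^3$ \cite{Papas}, but the proofs use isogeny estimates for abelian varieties.

Our method builds on two earlier ideas. The first, due to Lawrence--Venkatesh \cite{LV}, is to compare the transcendence of a $p$-adic period map with the size of the centraliser of Frobenius. The second is to study a point together with its Frobenius conjugates. It appears in work of Buium \cite{Buium}, Scanlon \cite{Scanlon} and Buium--Poonen \cite{BP}; see also \cite{DP}.

\subsection{Outline of the proof}

A Tate class at $b$ gives a horizontal section of the Gauss--Manin connection that lies in $F^0$ at $b$. This imposes $g$ conditions. The same section, moved by Frobenius if necessary, lies in $F^0$ at each $\Q_p$-conjugate of $b$. The proof has four steps.
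\begin{enumerate}
\item A tuple of $k$ conjugates satisfies at least $kg-(n-1)$ conditions on $B^k$. When $k$ is large, the Ax--Schanuel theorem \cite{BT} gives finiteness, provided that the tuples stay in a quasi-compact region (Lemma~\ref{lem:linked}).
\item Highly ramified points can approach the boundary of a residue disc, and so leave every such region. We show that the horizontal section then grows quickly near each conjugate of $b$, whereas its total growth on the disc is limited. This forces the conjugates to form large clusters of fixed radius (Lemma~\ref{lem:clusters}), to which the first step applies.
\item The remaining points have bounded local degree. As in \cite{LV}, all but finitely many of them have a large Frobenius eigenspace.
\item Quadratic twisting does not change $E[2]$. So, in Theorem~\ref{thm:twists}, almost all of $\rho_{b,2}$ is independent of $b$ modulo $2$. For suitable $p$, this rules out large eigenspaces (Lemma~\ref{lem:mod2}).
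\end{enumerate}

\section{Families of surfaces with big monodromy}

Until Section~\ref{sec:twists}, we fix a family as in Theorem~\ref{thm:general}.

\subsection{Preliminaries}

The period map is non-constant, so $h\ge1$ by Griffiths transversality. Let $V$ be the split quadratic space of dimension $n$. Then $\g=\mathfrak{so}(V)=\wedge^2V$ is simple, and $\wedge^gV$ is irreducible under $\SO(V)$.

Let $\Fl$ be the variety of isotropic $g$-planes in $V$. It has dimension $gh+\binom g2$. We regard a point $F\in\Fl$ as a filtration $F^1\subset F^0=(F^1)^\perp\subset F^{-1}=V$. It induces a filtration on every representation of $\OO(V)$. For a subspace $W$ of such a representation, put
\[
t(W,F)=\sum_i i\dim\mathrm{gr}^i_FW .
\]

\begin{definition}
An \emph{incidence datum} is a triple $(\Lambda,\Omega,I)$, defined over $\Q$, where:
\begin{itemize}
\item $\Lambda$ is $V$ or $\g$;
\item $\Omega$ is an $\OO(V)$-stable constructible set of non-zero proper subspaces of $\Lambda$, all of the same dimension;
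\item $I\subset\Omega\times\Fl$ is an $\OO(V)$-stable constructible set on which $t(W,F)\ge0$.
\end{itemize}
We call $W$ and $F$ \emph{incident} if $(W,F)\in I$. The datum has \emph{codimension at least $c$} if, for every $W\in\Omega$, the filtrations incident with $W$ have codimension at least $c$ in $\Fl$.
\end{definition}

By $\OO(V)$-stability, these notions make sense in any $n$-dimensional quadratic space of characteristic $0$.

\subsection{Correspondences and functional transcendence}

An irreducible curve $T\subset B_\C^2$ that dominates both factors is a \emph{correspondence} if the algebraic monodromy group of $\pr_1^*\VV\oplus\pr_2^*\VV$ on its normalisation does not contain $\SO_n^2$.

\begin{lemma}\label{lem:psi}
There is a finite morphism $\psi$, from the smooth compactification $\overline B_\C$ to a smooth projective curve, such that the correspondences are exactly the components of $\{(b,b'):\psi(b)=\psi(b')\}$.
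\end{lemma}

\begin{proof}
By Goursat's lemma, $T$ is a correspondence if and only if the two pullbacks of $\mathfrak{so}(\VV)$ become isomorphic, as local systems of Lie algebras, on a finite cover of $T$. So the correspondences define an equivalence relation on very general points. It is enough to show that they are finite in number: we then obtain $\psi$ by sending a general point to its equivalence class, viewed in a symmetric power of $\overline B_\C$.

By the theorem of the fixed part, the horizontal maps between the two pullbacks form a rational Hodge structure of dimension $1$ and weight $0$. Hence they preserve the Hodge filtration. So $T$ identifies local branches of the period curve in $\Fl$, up to the group $A$ of automorphisms of $\g$ that preserve $\Fl$.

For $j\ge1$, take the $A$-translates of the $j$-jets of the period curve, and let $Y_j$ be their Zariski closure in the variety of $j$-jets of unparametrised smooth curves in $\Fl$. Since the connection and the Hodge filtration are algebraic, an $A$-invariant rational function on $Y_j$ gives a rational function $\phi$ on $B_\C$. If some such $\phi$ is non-constant, then every correspondence lies in the curve $\phi(b)=\phi(b')$, and we are done.

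Otherwise, each $Y_j$ has a dense orbit, by Rosenlicht's theorem. At a very general point of the period curve, the motion of the $j$-jet along the curve is then induced by an element of $\g$. So the space of elements of $\g$ whose vector fields are tangent to the curve to order $j$ at that point is non-zero. These spaces decrease with $j$, so some non-zero element of $\g$ is everywhere tangent to the curve. By analytic continuation, such elements form a monodromy-stable subspace, which must be $\g$. This is impossible, as $\g$ spans the tangent spaces of $\Fl$ and $\dim\Fl>1$.
\end{proof}

We write $r=\deg\psi$.

\begin{lemma}\label{lem:AS}
Let $Z\subset\Fl^k$ be closed of codimension at least $k$. Let $z\in B(\C)^k$ be a point at which the $\psi(z_i)$ are distinct, and choose a flat isometric frame of $\VV_\C$ near each $z_i$. Consider the germ at $z$ of the preimage of $Z$ under the product of the period maps. On each irreducible component of this germ, some coordinate is constant.
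\end{lemma}

\begin{proof}
Suppose that no coordinate is constant on a component $U$. Then $\dim U>k-\operatorname{codim}Z$. The theorem of Bakker--Tsimerman \cite[Thm.~1.1]{BT} states that a component of larger than expected dimension lies in a proper weak Mumford--Tate subvariety. Hence the monodromy Lie algebra of the Zariski closure of $U$ is a proper subalgebra of $\g^k$. It surjects onto each factor. By the Goursat--Ribet lemma, it fails to surject onto some pair of factors. The corresponding projection of $U$ lies in a correspondence, contradicting the choice of $z$.
\end{proof}

\section{Reduction modulo a large prime}

\subsection{The Gauss--Manin isocrystal}\label{sec:crystal}

We are free to remove finitely many points from $B$. By the semistable reduction theorem, there is then a finite \'etale Galois cover $C\to B$, with group $\Gamma$, over which the generic N\'eron--Severi classes are defined and the family extends to a projective semistable family over the compactification $\overline C$. The curve $C$ need not be geometrically connected. We call the points of $\overline C\setminus C$ \emph{cusps}.

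Let $p$ be so large that all of this spreads out over $\Z_p$. We will exclude finitely many further primes in Lemma~\ref{lem:unbounded}. The logarithmic de Rham realisation of $\VV$ is a filtered vector bundle $(\cV,\nabla,F)$ on $\overline C_{\Z_p}$, with a perfect pairing and a Frobenius structure. Let $\breve\Z_p=W(\overline\F_p)$, with fraction field $\breve\Q_p$. We fix an isomorphism $\C_p\cong\C$, and use it to evaluate $\psi$ on $C(\C_p)$.

We will use the following standard facts. For (a) and (b), see \cite[\S6]{Kato}, \cite{Ogus} and \cite[Ch.~17]{Kedlaya}. Fact (c) is the semistable comparison theorem, in the form \cite[Thm.~9.5]{CK}, combined with base change in log crystalline cohomology and the Hyodo--Kato isomorphism \cite[\S5]{HK}.

\begin{itemize}
\item[(a)] Let $x\in\overline C(\overline\F_p)$. Choose a coordinate $u$ over $\breve\Z_p$ on the residue disc $]x[$, vanishing at the cusp if the disc contains one. For the Frobenius lift $u\mapsto u^p$, the Frobenius matrix $\Phi$ is orthogonal and $p\Phi^{\pm1}$ is integral. On $]x[$ there is an isometric trivialisation $\cV\cong D_x\otimes\mathcal O$, with $D_x$ a $\breve\Q_p$-vector space, in which $\nabla=d+N_x\,du/u$ and Frobenius is a constant operator $\varphi$. The residue $N_x$ is nilpotent, and is zero unless $x$ is a cusp.

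\item[(b)] For each $R<1$, there is $R'\in(R,1)$ such that parallel transport is analytic on the set of pairs $(z,z')$ at distance at most $R$, with $z$ at distance at least $R'$ from every cusp. For each $j\ge0$, there is a horizontal isometry $\pr_2^*\cV\to\pr_1^*\cV$ on the tube of the graph of $\mathrm{Fr}^j\colon C_{\F_p}\to C_{\F_p}$. In the trivialisations of (a), it is the linearisation $D_{\mathrm{Fr}^jx}\to D_x$ of $\varphi^j$.

\item[(c)] If $z\in C(\Qb_p)$ lies in $]x[$, then $V_{z,p}$ is a semistable representation of $G_{\Q_p(z)}$. Its $(\varphi,N)$-module over $\breve\Q_p$ is $D_x$, with $N$ a non-zero multiple of $N_x$, and its filtration is $F(z)$. These identifications are canonical up to automorphisms $\exp(\lambda N_x)$. Up to such automorphisms, they commute with $G_{\Q_p}$ and $\Gamma$.
\end{itemize}

We will only consider $N_x$-stable subspaces of $\Lambda(D_x)$. The automorphisms $\exp(\lambda N_x)$ fix these subspaces and do not affect incidence with them.

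Let $b\in B(\Qb_p)$ be the image of $z$, and let $f(b)$ be the residue degree of $\Q_p(b)$. By (c), a Frobenius of $\Q_p(b)$ acts on $D_x$ as the composite of an element of $\Gamma$, the linearisation of $\varphi^{f(b)}$, and some $\exp(\lambda N_x)$.

\subsection{Horizontal sections on the generic disc}

Let $M$ be the sum of the non-trivial $\SO(V)$-isotypic components of an exterior power of $V$ or of $\g$. There are finitely many such $M$. The next lemma is modelled on Dwork's principle that the growth of horizontal sections is governed by the slopes of Frobenius \cite[Ch.~18]{Kedlaya}.

\begin{lemma}\label{lem:unbounded}
Let $p$ be sufficiently large. Let $K$ be a complete algebraically closed extension of $\C_p$, and let $z\in\overline C(K)$ reduce to a generic point of $\overline C_{\F_p}$. Let $\xi$ be a non-zero horizontal section of $M(\cV)$ on the open unit disc about $z$. If $\xi(z)\in F^0$, then $\xi$ is unbounded.
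\end{lemma}

\begin{proof}
Let $\kappa$ be the residue field of $K$, and embed $W(\kappa)$ in $K$. The disc is obtained from the completed local ring $W(\kappa)[[u]]$ of $C_{W(\kappa)}$ at the reduction of $z$.

In characteristic $0$, the connection on $\wedge^g\cV$ is irreducible. So it is generically spanned by finitely many derivatives of a generator of $\det F^1$. The same holds modulo $p$, for large $p$. Therefore
\begin{equation}\label{eq:wronskian}
\text{no non-zero horizontal linear form on $\wedge^g\cV\otimes\kappa[[u]]$ kills $\det F^1$.}
\end{equation}
The image of $p\Phi$ modulo $p$ has rank $g$ and has a horizontal basis. Pairing with its determinant is a horizontal linear form, whose value on $\det F^1$ is the Hasse invariant. By \eqref{eq:wronskian}, the Hasse invariant is non-zero at the generic point. Hence our crystal over $W(\kappa)[[u]]$ is ordinary.

By \cite[\S1.3]{DI}, its slope filtration is horizontal and opposite to $F$, and the graded pieces are constant. We may therefore identify $\cV$ with the constant graded quadratic module $V^{-1}\oplus V^0\oplus V^1$, where $F^i=\bigoplus_{j\ge i}V^j$, in such a way that
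\[
\nabla=d+\theta,\qquad \Phi=\nu\cdot\mu(p).
\]
Here $\mu(p)$ is multiplication by $p^i$ on $V^i$, and $\nu-1$ is integral and lowers degrees. By Griffiths transversality, $\theta$ has degree exactly $-1$. Write $\theta=\sum_{i\ge1}a_iu^i\,du/u$, with $a_i\in\g^{-1}\otimes W(\kappa)$.

Let $\phi$ be the Frobenius lift $u\mapsto u^p$. The part of degree $-1$ in the equation $d\Phi+\theta\Phi=\Phi\,\phi^*\theta$ reads $d\nu_{-1}+\theta=p^{-1}\phi^*\theta$. Comparing coefficients of $u^{pi}\,du/u$ gives
\begin{equation}\label{eq:cartier}
a_{pi}\equiv\phi(a_i)\pmod p .
\end{equation}
Moreover, the $a_i$ span $\g^{-1}\otimes\kappa$. Indeed, the part of $\wedge^gV$ of degree $g-1$ is $\g^{-1}\cdot\det V^1\cong\g^{-1}$. A linear form on it that kills every $a_i$, extended by zero in the other degrees, is horizontal and kills $\det F^1$. So it vanishes, by \eqref{eq:wronskian}.

Now suppose that $\xi$ is bounded, and let $\xi_w$ be its non-zero component of highest degree. Then $\xi_w$ is constant, and $w\ge0$ because $\xi(z)\in F^0$. Normalise so that $|\xi_w|=1$. Since $d\xi_{w-1}=-\theta\xi_w$, the vectors $a_i\xi_w/i$ are bounded. By \eqref{eq:cartier}, for each $i$ and all large $j$, the element $\phi^j(a_i)$ kills the reduction of $\xi_w$. Applying this to a finite spanning set of the $a_i$, we see that $\g^{-1}\otimes\kappa$ kills the reduction of $\xi_w$.

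However, for $w\ge0$, the map $M^w\to\operatorname{Hom}(\g^{-1},M^{w-1})$ is injective in characteristic $0$, and hence modulo large $p$. To see this, note that a vector in the kernel is also killed by $\g^{-2}=[\g^{-1},\g^{-1}]$. It therefore generates a submodule with non-negative degrees. The grading element has trace $0$ on this submodule, so it acts as zero. Thus $\g$ acts trivially, and the submodule is $0$. This contradiction proves the lemma.
\end{proof}

\section{Local degrees of exceptional points}

Fix a large prime $p$ and an incidence datum $(\Lambda,\Omega,I)$ of codimension at least $c\ge2$.

\begin{definition}
A point $z\in C(\Qb_p)$, with reduction $x$, is \emph{exceptional} if $\Lambda(V_{z,p})$ has a subspace $W\in\Omega$ such that $W$ is stable under the inertia group of $\Q_p(z)$ and the corresponding $(\varphi,N)$-submodule $D(W)\subset\Lambda(D_x)$ is incident with $F(z)$.
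\end{definition}

Every $G_{\Q_p}$-conjugate of an exceptional point is exceptional. Since $D(W)$ is defined over $\breve\Q_p$, the conjugates of $z$ under inertia are all incident with the \emph{same} subspace $D(W)$. Their number is the ramification index $e(z)$ of $\Q_p(z)$. If $\sigma$ lifts arithmetic Frobenius, then the linearisation of $\varphi^j$ carries $D(\sigma^jW)$ to $D(W)$, because $D(W)$ is $\varphi$-stable.

\subsection{Tuples in a quasi-compact region}

Let $k\ge1$. We consider two kinds of \emph{charts} $(\cU,\Omega')$ over $\C_p$.
\begin{itemize}
\item[(A)] $\cU$ is a product of closed discs in residue discs $]x_1[,\dots,]x_k[$. We are given isometries $D_{x_i}\cong D_{x_1}$ that match the residues up to non-zero scalars, and a constructible set $\Omega'\subset\Omega$ of $N_{x_1}$-stable subspaces of $\Lambda(D_{x_1})\otimes\C_p$.
\item[(B)] $\cU$ is a quasi-compact rigid open subset of $C^k$. We are given horizontal isometries $\pr_i^*\cV\cong\pr_1^*\cV$ on $\cU$, and $\Omega'=\Omega$.
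\end{itemize}
In both cases, we can view $F(z_1),\dots,F(z_k)$ as filtrations on a single space. We call $z\in\cU\cap C^k$ \emph{linked} if the $\psi(z_i)$ are distinct and some $W\in\Omega'$ is incident with every $F(z_i)$.

\begin{lemma}\label{lem:linked}
Suppose that $\dim\Omega'\le k(c-1)$. Then there is a finite subset of $C(\C_p)$ that contains at least one coordinate of every linked tuple.
\end{lemma}

\begin{proof}
Let $z$ be linked. For $S\subset\{1,\dots,k\}$, let $\delta_S(z)\ge0$ be the dimension of the set of $W\in\Omega'$ that are incident with $F(z_i)$ for all $i\in S$. The quantity $\delta_S(z)+(c-1)|S|$ is at least as large for $S=\{1,\dots,k\}$ as for $S=\emptyset$. So we can choose a non-empty $S$ that maximises it.

The level sets of $\delta_S$ are constructible in the analytic Zariski topology of $\cU$, which is noetherian. Decompose each of them, once and for all, into finitely many irreducible locally closed pieces. Let $Y$ be a piece containing $z$. We claim that the coordinates indexed by $S$ are constant on $Y$. The lemma follows, since there are finitely many possibilities for $S$ and $Y$.

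Write $S=S_0\sqcup S_1$, where $S_0$ indexes the coordinates that are constant on $Y$, and suppose that $S_1\ne\emptyset$. Choose compatible flat frames near $z$. In case (A), they differ from the constant frames by automorphisms $\exp(\lambda N_{x_i})$, so incidence is unchanged. Consider the tuples $(W,(F_i)_{i\in S_1})$ in which $W\in\Omega'$ is incident with each $F_i$, and with $F(z_i)$ for each $i\in S_0$. They form a set of dimension at most
\[
\delta_{S_0}(z)+|S_1|(\dim\Fl-c).
\]
Hence the points of $\Fl^{S_1}$ over which the fibre has dimension $\delta_S(z)$ lie in a closed set $Z$ with
\[
\operatorname{codim}Z\ge c|S_1|+\delta_S(z)-\delta_{S_0}(z)\ge|S_1|.
\]
The last inequality holds by the maximality of $S$.

A formal branch of $Y$ at $z$ maps into the formal preimage of $Z$ in $C^{S_1}$, and none of these coordinates is constant on it. The formal period maps depend only on the algebraic connection, the filtration and the initial frames. So, via $\C_p\cong\C$, this formal preimage is the completion of a complex analytic germ as in Lemma~\ref{lem:AS}. Irreducible analytic germs remain irreducible after completion, so this contradicts that lemma.
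\end{proof}

\subsection{Clusters of conjugates}

\begin{lemma}\label{lem:clusters}
Let $(z_i)$ be a sequence of exceptional points with $e(z_i)\to\infty$. Suppose that each closed subdisc of each residue disc contains only finitely many of them. Then for every integer $A$, there is a radius $R<1$ such that, for infinitely many $i$, at least $A$ inertia conjugates of $z_i$ lie within distance $R$ of $z_i$.
\end{lemma}

\begin{proof}
Let $z$ be exceptional, with subspace $W$, and let $M$ be the non-invariant part of $\wedge^{\dim W}\Lambda$. Since $\Lambda$ is irreducible, a generator of $\det D(W)$ has non-zero projection to $M(D_x)$. This projection is killed by $N_x$. It therefore defines a horizontal section $\xi$ of $M(\cV)$ on all of $]x[$. The section $\xi$ is defined over $\breve\Q_p$ and spans a Frobenius-stable line. Since $t(D(W),F(z))\ge0$, we have $\xi(z)\in F^0$.

Write $\xi$ in an integral basis. Define its \emph{degree} on a closed disc to be the largest index of a dominant term in its Taylor expansion there. This is the number of zeros in the disc of a sufficiently general linear combination of the entries of $\xi$. So the degree on a disc is at least the sum of the degrees on any collection of disjoint subdiscs.

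We first bound the degree from above. Let $\gamma(s)$ be the logarithm to base $p$ of the supremum of $|\xi|$ on $|u|\le p^{-s}$. We have $\Phi\,\phi(\xi)=\alpha\xi$ for a scalar $\alpha$. Evaluating at $u=0$ and using (a), we see that $|\alpha|^{\pm1}$ is bounded in terms of $p$ and $M$. Hence
\[
\gamma(s/p)\le\gamma(s)+C_0,
\]
with $C_0>0$ independent of $z$ and $s$. If $\xi$ has degree $d$ on $|u|\le p^{-s}$, then $\gamma(s/p)\ge\gamma(s)+ds(1-1/p)$. Thus $d\le2C_0/s$. As $u(z)$ has valuation at least $1/e(z)$, we conclude that
\begin{equation}\label{eq:upper}
\text{$\xi$ has degree at most $2C_0\,e(z)$ on the disc $|u|\le|u(z)|$.}
\end{equation}

We next bound the degree from below. Let $\xi_i$ be the section attached to $z_i$. After passing to a subsequence, all the $z_i$ are integral points of one affine open subset of $\overline C_{\Z_p}$, with an \'etale coordinate and a basis of $\cV$. Rescale over $\C_p$ so that $|\xi_i(z_i)|=1$; this does not change any degree. The $j$-th Taylor coefficient of $\xi_i$ at $z_i$ is
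\[
\xi_{i,j}=G_j(z_i)\,\xi_i(z_i)/j!,
\]
where the matrix $G_j$ is independent of $i$ and is regular away from the cusps.

Fix a non-principal ultrafilter. Let $K$ be the ring of bounded sequences in $\C_p$, modulo those that tend to $0$ along the ultrafilter. It is a complete algebraically closed valued field. The $z_i$ define a point $z_\infty\in\overline C(K)$. By hypothesis, $z_\infty$ does not lie in the residue disc of any closed point, so it reduces to a generic point. The limits $\xi_{\infty,j}$ of the $\xi_{i,j}$ are the Taylor coefficients of a non-zero horizontal section whose value at $z_\infty$ lies in $F^0$. By Lemma~\ref{lem:unbounded}, they are unbounded.

Choose an integer $A'\ge2C_0A$. There are then $j\ge A'$ and $R<1$ such that
\[
|\xi_{\infty,j}|R^j>\max_{j'<A'}|\xi_{\infty,j'}|.
\]
The same inequality holds for $\xi_i$, for infinitely many $i$. For these $i$, the degree of $\xi_i$ on the disc of radius $R$ about $z_i$ is at least $A'$. By Galois symmetry, the same is true about each inertia conjugate of $z_i$.

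If $|u(z_i)|\le R$, then all $e(z_i)$ conjugates lie in one such disc, and $e(z_i)\ge A$ for large $i$. Otherwise, these discs lie in $|u|\le|u(z_i)|$. By \eqref{eq:upper}, there are at most $2C_0e(z_i)/A'\le e(z_i)/A$ of them. Inertia permutes them transitively, so each contains at least $A$ conjugates.
\end{proof}

\subsection{The local finiteness theorem}

\begin{theorem}\label{thm:local}
Suppose that $\dim\Omega\le k(c-1)$. For $z\in C(\Qb_p)$, write $b$ for its image in $B$ and $x$ for its reduction.
\begin{enumerate}
\item The exceptional points have bounded ramification index, and all but finitely many of them satisfy $f(b)<rk$.
\item Let $\mathcal S\subset C(\Qb_p)$ be a set of points of bounded degree over $\Q_p$. For each $z\in\mathcal S$, let $\tau$ be a Frobenius of $\Q_p(b)$. Suppose that some member of $\Omega$ in $\Lambda(D_x)\otimes\C_p$ is stable under $\tau$ and $N_x$ and is incident with $F(z)$. Then, for all but finitely many $z\in\mathcal S$, the set $\Omega^\tau$ of $\tau$-stable members of $\Omega$ has dimension at least $c$.
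\end{enumerate}
\end{theorem}

\begin{proof}
Suppose first that there are exceptional points $z_i$ with $e(z_i)\to\infty$. Put $A=rk|\Gamma|$. Among any $A$ points of $C$, there are $k$ at which $\psi$ takes distinct values.

If infinitely many $z_i$ lie in one closed subdisc of a residue disc, then after enlarging the subdisc we may assume that it is centred at $u=0$. It then contains all their inertia conjugates. For large $i$, suitable inertia conjugates of $z_i$ form a linked tuple in a fixed chart of type (A). Otherwise, Lemma~\ref{lem:clusters} applies. For infinitely many $i$, we obtain a linked tuple of conjugates of $z_i$, all within distance $R$ of each other and at distance at least $R'$ from the cusps. By (b), these tuples lie in a fixed chart of type (B). In either case, Lemma~\ref{lem:linked} shows that infinitely many $z_i$ have a conjugate in a fixed finite set. This is impossible, so $e(z)$ is bounded, say by $e_0$.

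Now suppose that infinitely many exceptional points have $f(b)\ge rk$. For each of them, the points $\sigma^jb$ with $0\le j<rk$ are distinct. So $\psi$ takes distinct values at $k$ of the points $\sigma^jz$. After conjugating and passing to an infinite subset, we may assume that these are given by fixed exponents $0=j_1<\dots<j_k$.

If infinitely many of the points $z$ lie in one residue disc, then the tuples $(\sigma^{j_1}z,\dots,\sigma^{j_k}z)$ are linked in a fixed chart of type (A). Its discs have radius $p^{-1/e_0}$, and its isometries are the linearisations of the $\varphi^{j_i}$. Otherwise, infinitely many of the $z$ reduce to points of $C_{\F_p}$. Fix $R\in(p^{-1/e_0},1)\cap p^\Q$. The tuples lie in the closed tube of radius $R$ around the curve $\{(\mathrm{Fr}^{j_1}x,\dots,\mathrm{Fr}^{j_k}x)\}\subset C_{\F_p}^k$. By (b), this is a chart of type (B), in which the tuples are linked. Again we contradict Lemma~\ref{lem:linked}. This proves (i).

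For (ii), the set $\mathcal S$ lies in finitely many closed subdiscs. On each of them, $\tau$ takes only finitely many values modulo the automorphisms $\exp(\lambda N_x)$, by the last paragraph of Section~\ref{sec:crystal}. So there are finitely many possibilities for the set $\Omega'$ of members of $\Omega$ that are stable under both $\tau$ and $N_x$. Whenever $\dim\Omega'\le c-1$, apply Lemma~\ref{lem:linked} with $k=1$.
\end{proof}

\subsection{The proofs of Theorem~\ref{thm:general} and Corollary~\ref{cor}}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Take $\Lambda=V$ and $\Omega=\PP(V)$, and declare a line to be incident with $F$ if it lies in $F^0$. Containing a given line in $F^1$ has codimension at least $n-g-1\ge g$. Containing it in $F^0$ but not in $F^1$ has codimension at least $g$. So we may take
\[
c=g,\qquad k=\left\lceil\frac{n-1}{g-1}\right\rceil,\qquad J=rk.
\]
Suppose that the space $T\subset V_{b,p}$ of Tate classes is non-zero. A place $w\mid p$ gives a point of $B(\Qb_p)$, which we lift to $z\in C(\Qb_p)$. Over $\Q_p(z)$, the representation $T$ is semistable and has finite image, so it is unramified. Hence $D(T)$ is killed by $N_x$ and lies in $F^0(z)$. Any line in $T$ shows that $z$ is exceptional, and (i) follows from Theorem~\ref{thm:local}(i).

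A Frobenius $\tau$ preserves $D(T)$, so it has an eigenline in $D(T)\otimes\C_p$. By Theorem~\ref{thm:local}(ii), we have $\dim\PP(V)^\tau\ge g$ with finitely many exceptions. This gives (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
A jump in the Picard number can only occur at an algebraic point $b$, and it gives a non-zero Tate class in $V_{b,p}$ for every $p$. The orthogonal complement of $V_{b,p}$ is spanned by divisors. So (i) follows from Theorem~\ref{thm:general}.

For (ii), use Chebotarev's theorem to choose finitely many large primes with Frobenius elements that topologically generate a uniform open subgroup of $\operatorname{Gal}(L/\Q)$. The $J!$-th powers of these elements generate an open subgroup. By Theorem~\ref{thm:general}(i), it fixes all but finitely many jumping points in $B(L)$. These points are therefore defined over a single number field, and there are finitely many of them by \cite{CT}.
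\end{proof}

\section{Quadratic twists of a fixed elliptic surface}\label{sec:twists}

In this section, we prove Theorem~\ref{thm:twists}. Let $Z$ be the set of roots of $P$, and let $S\subset\PP^1(\Qb)$ consist of $\infty$ and the points of bad reduction of $E$. All implied constants depend only on $E$. We take $m$ to be large, so in particular $Z\cap S=\emptyset$. The surfaces $X_b$ form a smooth projective family over a dense open subset $B\subset\mathbb A^1$.

\subsection{The monodromy group}

Let $\VV$ be the orthogonal complement of the trivial lattice. Its fibre at $b$ is $H^1(\PP^1,j_*\mathcal G_b)(1)$, where $\mathcal G_b$ is the first cohomology of the smooth fibres of $X_b$ and $j$ is the inclusion of their base; see \cite[\S6]{DWW}. Twisting creates $m+1$ fibres of type $I_0^*$, each of which adds $2$ to the conductor and $6$ to the Euler number. Hence
\begin{equation}\label{eq:hodge}
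n=2m+O(1),\qquad g=n/4+O(1),\qquad h=n/2+O(1).
\end{equation}
The following lemma is of a kind due to Katz \cite{KatzT}. It implies that $\VV$ contains no generic divisor class, so our notation agrees with that of the introduction.

\begin{lemma}
The family $(X_b)$ has big monodromy.
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the local system attached to the twist of $E$ by $P$. It is irreducible of rank $2$, and $\VV$ is its middle convolution with the quadratic character $\chi$. By \cite[\S\S2.9, 3.3]{KatzR}, $\VV_\C$ is irreducible. Moreover, at each finite point, its quotient by the local invariants is the twist by $\chi$ of the corresponding quotient of $\mathcal G$. So the local monodromy is a non-trivial unipotent element at each point of $Z$, and a reflection at a multiplicative place. At every finite point of $S$, it is an element $\gamma$ with $\operatorname{rank}(\gamma-1)\le2$.

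Let $G$ be the algebraic monodromy group. It permutes the isotypic components of $G^\circ$ transitively, and the unipotent generators lie in $G^\circ$. If an element with $\operatorname{rank}(\gamma-1)\le2$ moves a component, then the components have dimension at most $2$, and it moves at most four of them. So if there were several components, we would have $n\le8|S|$.

Thus $V=V_1\otimes V_2$, where $G^\circ$ acts irreducibly on $V_1$ and trivially on $V_2$, and $\dim V_1\ge2$. Every element of $G$ is a tensor product of automorphisms. Since $G$ contains a reflection, $\dim V_2=1$. So $G^\circ$ is irreducible.

Let $v$ span the $(-1)$-eigenspace of the reflection. Decomposing under the reflection, we have $\operatorname{Lie}G=\mathfrak h^+\oplus(v\wedge V')$ for some $V'\subset v^\perp$. The subspace $\C v+V'$ is stable under both summands, so $V'=v^\perp$. Finally, $v\wedge v^\perp$ generates $\mathfrak{so}(V)$.
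\end{proof}

\begin{lemma}\label{lem:r}
For this family, $r=1$.
\end{lemma}

\begin{proof}
We first show that the fibres $E_a$, for $a\in Z$, are pairwise non-isogenous over $\Qb$. The Galois group acts primitively on $Z$, and $m$ exceeds the degree of $j(E)$. So their $j$-invariants are distinct, and if two of them are isogenous, then all of them are. In that case, the splitting field of $P$ lies in $\Q(a,(E_a)_{\mathrm{tors}})$. Then $A_{m-1}$ is a composition factor of a closed subgroup of $\mathrm{GL}_2(\widehat\Z)$, contrary to Dickson's classification.

Now suppose that $a\in Z$ and $\psi(a')=\psi(a)$. A branch of some correspondence $T$ passes through $(a,a')$. As $n>8$, every automorphism of $\mathfrak{so}_n$ comes from $\OO_n$. So, as in the proof of Lemma~\ref{lem:psi}, the two pullbacks of $\VV$ to a finite cover of $T$ are isomorphic as rational variations of Hodge structure. In particular, the local monodromy at $a'$ is infinite, so $a'\in Z\cup S$.

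As $b\to a$, the double cover $y^2=P(t)(t-b)$ acquires a node above $a$, and the pullback of the elliptic surface acquires the double curve $E_a$. By the weight spectral sequence, the piece of weight $-1$ in the limit mixed Hodge structure of $\VV$ at $a$ is a subquotient of $H^1(E_a,\Q)(1)$. It is non-zero, since the local monodromy is a non-trivial unipotent element with Jordan blocks of size at most $2$. So it equals $H^1(E_a,\Q)(1)$. If $a'\in Z$, it follows that $E_a$ and $E_{a'}$ are isogenous, and so $a'=a$.

Therefore at least $m-|S|\ge3$ fibres of $\psi\colon\PP^1\to\PP^1$ consist of a single point. By the Riemann--Hurwitz formula, $\psi$ has degree $1$.
\end{proof}

\subsection{Eigenvalues of Frobenius}

Let $\mathcal P$ be the set of odd primes that are unramified in the splitting field of $P$ and whose Frobenius has a cycle on $Z$ of odd length at least $m-1$. Such permutations lie in $A_m$, so $\mathcal P$ has positive density. The next lemma is a cohomological form of $2$-descent.

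\begin{lemma}\label{lem:mod2}
Let $p\in\mathcal P$ and $b\in B(\Qb_p)$. Every eigenvalue of a Frobenius $\tau$ of $\Q_p(b)$ has multiplicity at most $2f(b)+O(1)$.
\end{lemma}

\begin{proof}
By Ochiai's theorem \cite[Thm.~D]{Ochiai}, the alternating trace of each positive power of $\tau$ on the $p$-adic Weil--Deligne representations of $X_b$ equals its alternating trace on $\ell$-adic cohomology. The cohomology of $X_b$ is spanned by $V_b$ and algebraic classes. So we may compute the characteristic polynomial on $V_{b,2}$, and it is enough to bound the multiplicities of its roots modulo $2$.

Put $U=\PP^1\setminus(S\cup\{b\})$ and $U'=U\setminus Z$, over $\Qb_p$. The sheaf $V_2E^{(b)}$ has no local invariants at the points of $Z$. So $V_{b,2}$ is a quotient of $H^1_c(U',V_2E^{(b)})$ by a subspace of dimension $O(1)$. The reduction of $T_2E^{(b)}$ is $E[2]$, which is lisse on $U$. In the Grothendieck group of mod $2$ Galois representations, we have
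\[
-[R\Gamma_c(U',E[2])]=\Bigl[\bigoplus_{a\in Z}E_a[2]\Bigr]-[R\Gamma_c(U,E[2])],
\]
and the cohomology of the last complex has dimension $O(1)$. It therefore suffices to consider $\bigoplus_{a\in Z}E_a[2]$.

The element $\tau$ has at most $f(b)+1$ orbits on $Z$, each of odd length. An orbit of length $l$ contributes a factor $Q(X^l)$ to the characteristic polynomial, where $Q\in\F_2[X]$ is quadratic and $Q(0)\ne0$. Since $l$ is odd, the roots of this factor have multiplicity at most $2$.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:twists}}

Fix a large prime $p\in\mathcal P$. We will apply Theorem~\ref{thm:local} with $k=40$. By Lemmas~\ref{lem:r} and~\ref{lem:mod2}, there is a constant $\mu=O(1)$ that bounds the multiplicities of Frobenius eigenvalues whenever $f(b)<rk$. We take $m$ so large that $\mu<n/36$.

\begin{proposition}\label{prop:irred}
The representation $\rho_{b,p}$ is irreducible over $\Q_p$ for all but finitely many $b\in B(\Qb)$.
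\end{proposition}

\begin{proof}
For $1\le j\le n/2$, let $\Omega$ be the Grassmannian of $j$-planes in $V$, with incidence defined by $t(W,F)\ge0$. We claim that this datum has codimension at least $c=\lceil jn/36\rceil$.

Fix $W$, and stratify $\Fl$ by the numbers $w_i=\dim\mathrm{gr}^i_FW$. Incidence means that $w_1\ge w_{-1}$. Consider a tangent vector
\[
X\in\g^{-1}\cong\operatorname{Hom}(\mathrm{gr}^1V,\mathrm{gr}^0V)\cong\operatorname{Hom}(\mathrm{gr}^0V,\mathrm{gr}^{-1}V).
\]
If $X$ is tangent to a stratum, then it maps $\mathrm{gr}^1W$ into $\mathrm{gr}^0W$, and $\mathrm{gr}^0W$ into $\mathrm{gr}^{-1}W$. So the stratum has codimension at least
\[
\max\bigl(w_1(h-w_0),\ w_0(g-w_{-1})\bigr).
\]
By \eqref{eq:hodge}, an incident stratum falls into one of three cases.
\begin{itemize}
\item If $w_1\ge n/8$, then $h-w_0\ge n/9$, and the first term is at least $n^2/72$.
\item If $w_1<n/8$ and $w_0\ge j/2$, then $g-w_{-1}\ge n/9$, and the second term is at least $jn/18$.
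\item If $w_0<j/2$, then $w_1\ge j/4$ and $h-w_0\ge n/5$, and the first term is at least $jn/20$.
\end{itemize}
This proves the claim. For large $n$, we have $\dim\Omega\le jn\le40(c-1)$.

Now suppose that $\rho_{b,p}$ has a non-zero proper subrepresentation $W$. Replacing $W$ by $W^\perp$ if necessary, we may assume that $j=\dim W\le n/2$. The character $\det\operatorname{Ind}_{\Q(b)}^\Q W$ is de Rham and pure of weight $0$, so it has finite order. Hence
\[
\sum_{w\mid p}[\Q(b)_w:\Q_p]\;t\bigl(D_{\mathrm{dR},w}(W),F\bigr)=0.
\]
At some place $w$, the summand is non-negative. This place gives an exceptional point above $b$, and $D(W)$ is stable under Frobenius.

By Theorem~\ref{thm:local}, with finitely many exceptions, we have $f(b)<40$ and $\dim\Omega^\tau\ge c$. But a $\tau$-stable subspace is a sum of subspaces of the generalised eigenspaces of $\tau$. So $\dim\Omega^\tau\le j\mu<c$. Thus only finitely many $b$ occur.
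\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:twists}]
Suppose that $\rho_{b,p}$ is irreducible and that its image is not open. The Lie algebra $\mathfrak h$ of its algebraic monodromy group is reductive. It is non-zero, because the Hodge--Tate weights are not all $0$. It is a proper subalgebra of $\g$, because a compact Zariski dense subgroup of $\SO(V_{b,p})$ is open.

Let $W=\mathfrak h$ if $\mathfrak h$ is semisimple. Otherwise, let $W$ be the centraliser in $\g$ of the centre of $\mathfrak h$. Then $W$ is a non-zero proper Galois-stable subalgebra of $\g$, and is either semisimple or a Levi subalgebra. Its normaliser $\mathfrak n$ is a proper reductive subalgebra.

We claim that $\dim\mathfrak n\le n^2/4$. By Clifford theory, the irreducible constituents of $V_{b,p}\otimes\Qb_p$ under $\mathfrak n$ have a common dimension $d$. Suppose that $d\le n/2$. The space is an orthogonal sum of non-degenerate irreducible modules and of dual pairs of isotropic ones, so $\dim\mathfrak n\le nd/2\le n^2/4$. Suppose instead that $d=n$. Then $\mathfrak n$ is semisimple. If it is not simple, it preserves a decomposition into a tensor product of two self-dual spaces, so $\dim\mathfrak n\le n^2/8+O(n)$. If it is simple, then either it is exceptional or the representation is not the standard one, and Weyl's dimension formula gives $\dim\mathfrak n=O(n)$. This proves the claim.

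Let $\Omega$ be the set of semisimple or Levi subalgebras of $\g$, of a given positive dimension, whose normalisers have dimension at most $n^2/4$. It is a finite union of $\OO(V)$-orbits. Declare $W$ and $F$ to be incident if $F$ is split by a cocharacter of the normaliser of $W$. In that case $t(W,F)=0$. The filtrations incident with $W$ form finitely many flag varieties of a reductive group of dimension at most $n^2/4$, so they have dimension at most $n^2/8$. By \eqref{eq:hodge}, $\dim\Fl=5n^2/32+O(n)$. So this datum has codimension at least $c=\lceil n^2/36\rceil$, and $\dim\Omega\le n^2/2\le40(c-1)$.

The Hodge filtration of a de Rham representation is split by a cocharacter that preserves $D_{\mathrm{dR}}$ of every subrepresentation of every tensor construction, since $D_{\mathrm{dR}}$ is an exact filtered tensor functor \cite[IV.2]{Saavedra}. So every $p$-adic point above $b$ is exceptional. By Theorem~\ref{thm:local}, with finitely many exceptions, we have $f(b)<40$ and $\dim\Omega^\tau\ge c$.

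Let $\tau_s$ be the semisimple part of $\tau$. A $\tau$-stable subspace is $\tau_s$-stable. On each orbit, the tangent space to the fixed locus of $\tau_s$ is a quotient of $\g^{\tau_s}$. Hence $\dim\Omega^\tau\le n\mu<c$. So only finitely many $b$ occur. Together with Proposition~\ref{prop:irred}, this shows that $\rho_{b,p}$ has open image for all but finitely many $b$.

For such $b$ and for $j<n$, the Tate classes in $V_{b,p}^{\otimes j}$ are the $\SO_n$-invariants. By classical invariant theory, they are generated by the intersection form, which is a component of the class of the diagonal. The rest of the cohomology of $X_b$ is algebraic. This completes the proof of (ii).

Finally, by the Shioda--Tate formula, a point of infinite order in $E^{(b)}(\C(t))$ gives a non-zero divisor class in $\VV_b$. This cannot happen if $b$ is transcendental, since $X_b$ is then the geometric generic fibre. If $b$ is algebraic, it gives a non-zero Tate class in $V_{b,p}$, so the image of $\rho_{b,p}$ is not open. This proves (i).
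\end{proof}

\end{document}
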